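\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\def\PP{\mathbf{P}}
\def\GG{\mathbf{G}}
\def\OO{\mathcal{O}}
\def\cM{\mathcal{M}}
\def\cS{\mathcal{S}}
\def\cU{\mathcal{U}}
\def\cV{\mathcal{V}}
\def\cW{\mathcal{W}}
\def\cF{\mathcal{F}}
\def\Mb{\overline{\mathcal{M}}_8}
\def\Sb{\overline{\mathcal{S}}_8^+}
\def\BN{\overline{\mathcal{M}}_{8,7}^2}
\def\thet{\overline{\Theta}_{\mathrm{null}}}
\def\X{\mathfrak{X}}
\def\Xt{\widetilde{\mathfrak{X}}}
\def\B{\mathfrak{B}}
\def\fP{\mathfrak{P}}
\def\Gr{\mathrm{Gr}}
\def\Cl{\mathrm{Cl}}
\def\ad{\operatorname{ad}}
\def\reg{\mathrm{reg}}

\begin{document}
\title[The Calabi-Yau model of $\Sb$]{The Calabi-Yau model of the moduli space of even spin curves of genus $8$}
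\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Genus $8$ is the turning point in the birational geometry of the moduli spaces $\overline{\cS}_g^+$ of even spin curves. These spaces are of general type for $g\geq 9$ by \cite{F}. Farkas and Verra \cite{FV} proved that they are uniruled for $g\leq 7$ and that $\kappa(\Sb)=0$. They expected a birational model of $\Sb$ with trivial canonical class and asked for its modular meaning. The existence of a Calabi-Yau model is recorded as a question in \cite[Section 3]{V}.

Kodaira dimension zero leaves much undecided. It does not determine the plurigenera, and it does not distinguish a Calabi-Yau variety from a finite quotient of an abelian variety or of a product. The aim of this paper is to settle these points for $\Sb$.

Let $\pi:\Sb\to \Mb$ be the forgetful map, let $\thet\subset \Sb$ be the divisor of vanishing theta-nulls, and let $\B:=\pi^*(\BN)$ be the divisor of spin curves lying over the closure of the locus of plane septics. We consider the open subsets
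$$\cV:=\{[X,\eta]\in \Sb: X \mbox{ has no separating node}\},\qquad \cU:=\cV-(\thet\cup \B),$$
and, denoting by $\lambda$ the Hodge class, we set
$$\X:=\mathrm{Proj}\ \bigoplus_{n\geq 0}H^0(\cU, n\lambda).$$
By a \emph{minimal model} we mean a projective $\mathbb Q$-factorial birational model with terminal singularities and nef canonical class.

\begin{theorem}\label{minimal}
The variety $\X$ is the unique minimal model of $\Sb$. It has Picard number one and contains the moduli space $\cU$ as an open subset whose complement has codimension at least two. Its canonical class has order exactly two:
$$2K_{\X}\sim 0,\qquad K_{\X}\not\sim 0.$$
\end{theorem}

Thus $\X$ has a canonical double cover $\Xt\to \X$, which is \emph{quasi-\'etale}, that is, \'etale in codimension one. Following \cite{GGK}, a projective variety with canonical singularities and trivial canonical sheaf is an \emph{irreducible Calabi-Yau variety} if none of its finite quasi-\'etale covers carries a non-zero reflexive form of intermediate degree. Our main result is the following:

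\begin{theorem}\label{main}
The \'etale fundamental group of the smooth locus of $\X$ is $\mathbb Z/2$, and $\Xt$ is an irreducible Calabi-Yau variety of dimension $21$. Over the locus of smooth curves, this cover is given in the total space of $\lambda^{\otimes 13}$ by the equation
$$w^2=\chi_{22}\cdot \vartheta^8,$$
where $\chi_{22}$ is a section of $\lambda^{\otimes 22}$ with divisor $\cM_{8,7}^2$ and $\vartheta$ is the theta constant of the spin curve.
\end{theorem}

By \cite{GGK}, the singular Ricci-flat K\"ahler metrics of $\Xt$ therefore have holonomy $SU(21)$. For the moduli space itself we obtain:

\begin{corollary}\label{invariants}
A smooth projective model of $\Sb$ has plurigenera $P_{2m}=1$ and $P_{2m+1}=0$ for all $m\geq 0$, and it carries no non-zero holomorphic $p$-form for $p\geq 1$. The birational automorphism group of $\Sb$ is finite.
\end{corollary}

In particular $p_g=0$, so no model of $\Sb$ with canonical singularities has trivial canonical sheaf. The expectation of \cite{FV} holds for $\mathbb Q$-divisor classes, but it holds literally only after a double cover. The moduli space is related to a Calabi-Yau $21$-fold as an Enriques surface is related to a $K3$ surface.

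Our last result exhibits a geometric polarization of $\X$ and shows what becomes of the theta-null divisor. A curve $C$ of genus $8$ without a $\mathfrak g^2_7$ is a linear section of $G(2,6)$, see \cite{M}, and so carries a distinguished rank two bundle $E$. Let $\ad E$ be its bundle of traceless endomorphisms.

\begin{theorem}\label{point}
The closure in $\X$ of the locus $\{[C,\eta]: H^0(C,\ad E\otimes \eta)\neq 0\}$ is an ample divisor. The map $\Sb\dashrightarrow \X$ contracts $\thet$ to a single point, which lies outside this divisor and is a singular point of $\X$. In particular, $\Sb$ has no smooth minimal model.
\end{theorem}

We briefly describe the proofs and their sources. The covering curves constructed in \cite{FV} are used throughout. They imply that $K_{\Sb}$ has numerical dimension zero, and the method of Druel \cite{Dr} and Gongyo \cite{Go} then produces $\X$. Terminality is a Reid-Tai computation in the manner of \cite{HM} and \cite{Lu}. The closest precedent for Theorem \ref{minimal} is the recent theorem of Wang \cite{W} that $\mathcal A_6$ has a unique minimal model, of Picard number one and with canonical class of order two. His proof also combines Reid-Tai estimates with the vanishing of a bicanonical form.

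For Theorem \ref{main} one must control all finite covers of $\cV$ branched along $\B$ and $\thet$. We adapt the approach of Abhyankar, Fulton \cite{Fu} and Nori \cite{No} to Zariski's conjecture, in which a smooth branch curve of positive self-intersection on a surface is shown to have central inertia. Our two divisors are rigid, but away from the boundary they are positive multiples of $\lambda$. One would like to restrict them to a sufficiently general complete surface inside $\cM_8$, and none is available. We replace it by the class
$$\kappa_4\lambda_7\lambda_8.$$
This class vanishes on the boundary, as Faber \cite{Fa} observed, and it obeys the Hodge index theorem by a result of Ross and Toma \cite{RT}.

Part of the question in \cite{FV} remains open. We do not give projective equations for $\X$, and our modular interpretation does not cover the subset $\X-\cU$ of codimension at least two.

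\section{Contracting the canonical divisor of $\Sb$}

We work over $\mathbb C$ and follow the conventions of \cite{FV}. The symbol $\equiv$ denotes $\mathbb Q$-linear equivalence. The map $\pi$ has degree $d=2^7\cdot 257$. The boundary of $\Sb$ has ten irreducible components $A_i, B_i$, where $0\leq i\leq 4$. Their classes satisfy $\pi^*\delta_0=\alpha_0+2\beta_0$ and $\pi^*\delta_i=\alpha_i+\beta_i$ for $i\geq 1$. The open set $\cV$ is the complement of the $A_i$ and $B_i$ with $i\geq 1$. The divisor $\thet$ is irreducible, and by \cite{F} and \cite{EH}
\begin{align*}
\thet&\equiv \tfrac14\lambda-\tfrac1{16}\alpha_0-\tfrac12(\beta_1+\cdots+\beta_4),\\
K_{\Sb}&\equiv 13\lambda-2\alpha_0-3\beta_0-(\alpha_1+\beta_1)-2\textstyle\sum_{i=1}^4(\alpha_i+\beta_i),\\
\BN&\equiv c\,(22\lambda-3\delta_0-14\delta_1-24\delta_2-30\delta_3-32\delta_4).
\end{align*}
Since $\Cl(\pi(\cV))=\mathbb Z\lambda\oplus \mathbb Z\delta_0$ by \cite{AC}, the constant $c$ is a positive integer.

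Set $V:=\mathbb C^6$, $\GG:=G(2,V)\subset \PP(\wedge^2V)$ and $\Gr:=G(8,\wedge^2V)$. Let $\Gr^\circ$ be the open set of those $U\in \Gr$ for which $C_U:=\GG\cap \PP(U)$ is an integral curve, smooth except for at most one node. A very general line in $\Gr$ is a Lefschetz pencil on a $K3$ surface of Picard number one. Hence $\Gr-\Gr^\circ$ has codimension at least two, and the moduli map $m:\Gr^\circ\to \Mb$ satisfies $m^*\lambda=9H$ and $m^*\delta_0=66H$, where $H$ is the Pl\"ucker class. We use the following results from \cite{M} and \cite[Sections 5 and 6]{FV}.

\vskip 3pt
\noindent (1) The map $m$ is dominant and its general fibre is a $PGL(V)$-orbit. Outside subsets of codimension two, it identifies $\Gr^\circ/PGL(V)$ with $\pi(\cV)-\BN$.

\vskip 3pt
\noindent (2) Let $[C,\eta]\in \thet$ be general. Then $C=C_U$, and there is a smooth quadric $\tilde Q\supset \GG$ whose restriction to $U$ has rank $3$, with ruling cutting out $\eta$. Let $N\subset U$ be the kernel of this restriction. There is a $9$-dimensional space $\Lambda$ with $U\subset \Lambda\subset N^{\perp}$ such that $S:=\GG\cap \PP(\Lambda)$ is a smooth $K3$ surface with elliptic pencils $|F_1|, |F_2|$ satisfying $C\in |F_1+F_2|$ and $\eta=\OO_C(F_1)$.

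\vskip 3pt
\noindent (3) A general pencil of hyperplanes of $\Lambda$ containing $N$ consists of stable curves, and on two of these hyperplanes $\tilde Q$ has rank $2$. The resulting curves $R\subset \Sb$ cover $\thet$, are contained in $\cV-\B$, and satisfy
$$R\cdot \lambda=9,\quad R\cdot \alpha_0=52,\quad R\cdot \beta_0=7,\quad R\cdot \thet=-1.$$

\noindent (4) The irreducible divisor $\BN$ is covered by curves which meet it negatively and are disjoint from $\Delta_1,\ldots,\Delta_4$.

\begin{lemma}\label{cone}
One has $c=1$.
\end{lemma}
\begin{proof}
On $\pi(\cV)$ there are a Weil divisor $G$ and a rational function $f$ with $\mathrm{div}(f)=\BN-cG$. The effective divisor $m^*\BN$ has degree $c(22\cdot 9-3\cdot 66)=0$, so it is zero. As $\mathrm{Pic}(\Gr^\circ)=\mathbb Z$ and the units on $\Gr^\circ$ are constant, $m^*f$ is a $c$-th power. The general fibre of $m$ is irreducible, so $f$ is itself a $c$-th power. Its order along $\BN$ is congruent to $1$ modulo $c$, hence $c=1$.
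\end{proof}

Consequently $K_{\Sb}\equiv D$, where
\begin{equation}\label{can}
D:=\tfrac12\B+8\thet+4\alpha_1+10\alpha_2+13\alpha_3+14\alpha_4+8\beta_1+14\beta_2+17\beta_3+18\beta_4
\end{equation}
is an effective $\mathbb Q$-divisor with support $\Sb-\cU$.

\begin{proposition}\label{mmp}
The divisor $\B$ is irreducible. The variety $\X$ is projective and $\mathbb Q$-factorial, with $\rho(\X)=1$ and $K_{\X}\equiv 0$. There is a birational contraction $\phi:\Sb\dashrightarrow \X$ which embeds $\cU$ as an open set whose complement has codimension at least two.
\end{proposition}
\begin{proof}
Write $D=P+N_\sigma(D)$ for the divisorial Zariski decomposition \cite{Nak}. The $\mathbb R$-divisor $P$ is effective and supported on $\mathrm{Supp}(D)$. Its class is a limit of movable classes, so it is non-negative on every family of curves covering a divisor.

We claim that $P=0$. Intersecting with $R$ shows that $\thet$ does not occur in $P$. Thus $\pi_*P$ is supported on $\BN\cup \Delta_1\cup\cdots\cup \Delta_4$. By the projection formula it is also non-negative on curves covering a divisor, so by (4) it does not contain $\BN$. Finally, moving the node along the component of genus $8-i$ covers $\Delta_i$ by curves which are negative on $\delta_i$ and trivial on the other $\delta_j$. Hence $\pi_*P=0$, which proves the claim.

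Fix an ample class $A$. By the claim, for small $\epsilon>0$ every component of $D$ lies in the stable base locus of $K_{\Sb}+\epsilon A$. Since $\Sb$ has quotient singularities, by \cite{BCHM} we may run the minimal model program with scaling of $A$ until $K+\epsilon A$ becomes semiample. This takes finitely many steps and contracts all components of $D$. Each step is $K$-negative, so its exceptional locus lies in the support of the transform of $D$, and $\cU$ is untouched. The outcome $X'$ is a $\mathbb Q$-factorial compactification of $\cU$ without boundary divisors, and $K_{X'}\equiv 0$.

By Putman's theorem \cite{Pu}, $H^2(\cS_8^+,\mathbb Q)=\mathbb Q$, therefore $\rho(\Sb)\leq 11$. The divisor $D$ has nine components besides those of $\B$, and each of its components lowers the Picard number by one. It follows that $\B$ is irreducible and $\rho(X')=1$. The big class $\lambda$ is then ample on $X'$, whence $X'=\X$.
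\end{proof}

\section{The singularities of $\X$}

We recall the local structure of $\Sb$ from \cite{Cor} and \cite{Lu}. Near a spin curve with stable model $C$, it is the quotient of $\mathbb C^{21}$ by a linear action of the automorphism group. The space of linear coordinates is the direct sum of one line for each node of $C$ and of the spaces
$$Q_\Gamma:=H^0(\Gamma, 2K_\Gamma+P_\Gamma).$$
Here $\Gamma$ runs over the components of the normalization of $C$, and $P_\Gamma\subset \Gamma$ is the preimage of the nodes. An automorphism inducing the identity on $C$ acts by changing the signs of the coordinates of the nodes which join some subcurve to its complement.

The \emph{age} of a linear map with eigenvalues $e^{2\pi i a_j}$, where $0\leq a_j<1$, is $\sum a_j$. We shall use the following fact from \cite[Section 1]{HM}:

\vskip 3pt
\noindent $(*)$ An automorphism of order at least $3$ of a smooth curve $\Gamma$ of genus at least $2$ has age at least $1$ on $H^0(\Gamma,2K_\Gamma)$.

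\begin{lemma}\label{threeconn}
If $C$ is the stable model of a point of $\cU$, then every proper subcurve of $C$ meets its complement in at least three nodes.
\end{lemma}
\begin{proof}
It suffices to show that $\BN$ contains the general union of two curves of genera $a$ and $7-a$ meeting in two points, for $a=1,2,3$. Move the first curve in a general pencil of plane cubics, of curves of type $(2,3)$ on $\PP^1\times \PP^1$, or of plane quartics, respectively, with the two points among the base points. The degrees $(\lambda,\delta_0)$ of these families are $(1,10)$, $(2,18)$ and $(3,25)$, and $\delta_i=0$ for $i\geq 1$. In each case $22\lambda-3\delta_0<0$.
\end{proof}

\begin{proposition}\label{terminal}
The variety $\X$ has terminal singularities.
\end{proposition}
\begin{proof}
Let $v$ be the valuation of a divisor which is exceptional over $\X$, and let $A$ denote log discrepancy. Then $A_{\X}(v)=A_{\Sb}(v)+v(D)$. We assume $A_{\X}(v)\leq 1$ and derive a contradiction.

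Clearly $v$ is exceptional over $\Sb$. Let $x$ be a general point of its centre, with stable model $C$. By Ludwig's theorem \cite{Lu}, the non-canonical points of $\Sb$ have an elliptic tail with trivial theta-characteristic, so they lie in $B_1$. Since $v(D)>0$ when $x\notin \cU$, either $x\in B_1$ or $x\in \cU$.

Extend $v$ to a $\mathbb Q$-valued valuation $w$ on the chart $\mathbb C^{21}$. Its inertia group is cyclic, with a generator $g$ such that $g^*f=e^{2\pi i w(f)}f$ for every eigenfunction $f$. For eigencoordinates $x_1,\ldots,x_{21}$ the usual Reid-Tai estimate gives
\begin{equation}\label{rt}
1\geq A_{\X}(v)\geq \sum_{j} w(x_j)+v(D).
\end{equation}
Let $\varphi$ be the automorphism of $C$ induced by $g$. All nodes of $C$ persist along the centre of $v$, so $w$ is positive on their coordinates. A $\varphi$-orbit of $\ell$ nodes therefore contributes strictly more than $(\ell-1)/2$ to (\ref{rt}). We conclude:

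\vskip 3pt
\noindent $(**)$ The automorphism $\varphi$ fixes every node, except possibly two which it interchanges. Its age on $\bigoplus Q_\Gamma$ is less than $1$ if $C$ is singular, and less than $\frac12$ if a node is moved.

\vskip 3pt
\noindent {\bf (i)} \emph{$x\in B_1$.} Let $T$ be an elliptic tail with odd theta-characteristic, attached to $\Gamma$, and let $t$ be the smoothing parameter of the corresponding node of $C$. By (\ref{can}) we have $v(D)\geq 8w(t)$, so $0<w(t)\leq \frac18$. If $T$ were moved, then a node would be moved and the age on $\bigoplus Q_\Gamma$ would be at least $\frac12$. Thus $\varphi$ preserves $T$ and $\Gamma$.

Its order on $T$ is $1,2,3,4$ or $6$. Its order $n$ on $\Gamma$ is at least $3$, since otherwise $w(t)\geq \frac16$. By $(*)$, the genus of $\Gamma$ is at most one. If $\Gamma$ is rational, then $P_\Gamma$ contains an orbit of length $n$. This forces $n=4$ and two interchanged nodes, while $-1$ is an eigenvalue on $Q_\Gamma$, contradicting $(**)$. If $\Gamma$ is elliptic, then $w(t)=\frac1{12}$, and $\varphi$ has order $4$ on $T$ or on $\Gamma$. It then acts by $-1$ on the square of the holomorphic differential of that curve, and the right side of (\ref{rt}) is at least $\frac12+\frac8{12}>1$.

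\vskip 3pt
From now on $x\in \cU$. If $g=1$, then $A_{\X}(v)\geq 2$. If $g\neq 1$ and $\varphi=1$, then $g$ has age at least $\frac32$ by Lemma \ref{threeconn}. So $\varphi\neq 1$.

\vskip 3pt
\noindent {\bf (ii)} \emph{$C$ is smooth.} By Wiman's bound, $\varphi$ has order $n\leq 34$. Each eigenspace of $H^0(2K_C)$ is the space of sections of a line bundle of degree at most $28/n$ on $C/\varphi$, so it has dimension at most $k:=\lfloor 1+28/n\rfloor$. As $k\leq 15$ and $kn\leq 62$, the age of $\varphi$ is at least
$$\frac1n\sum_{j=0}^{20}\Bigl\lfloor \frac jk\Bigr\rfloor\geq \frac{21(21-k)}{2kn}\geq \frac{126}{124}>1.$$

\noindent {\bf (iii)} \emph{$C$ is singular.} Suppose that a component is moved. All nodes joining its orbit to the rest of $C$ are then moved, so by Lemma \ref{threeconn} and $(**)$ this orbit is the whole curve. Some node is fixed, so $C$ has two components, and hence at most nine nodes. Then $\varphi$ interchanges two spaces $Q_\Gamma$ of dimension at least $6$, which is impossible. Therefore $\varphi$ preserves every component.

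Let $\Gamma$ be any component on which $\varphi$ has order $n>1$, and let $h$ be its genus. We claim that $n=2$. For $h\geq 2$ this follows from $(*)$. If $h\leq 1$ and $C$ is irreducible, then $\varphi^2$ fixes at least ten points of $\Gamma$, so it is trivial. If $C$ is reducible, then $P_\Gamma$ contains a $\varphi$-invariant triple of points fixed by $\varphi^2$. So $n>2$ would force $h=1$ and $n\in\{3,4,6\}$. The eigenvalues on $Q_\Gamma$ would include $\zeta^2,\zeta,\zeta$ for $n=3$, and $\zeta^2,\zeta,-\zeta$ for $n=4,6$, where $\zeta$ is a primitive $n$-th root of unity. In each case the age exceeds $1$, which proves the claim.

Let $h'$ be the genus of $\Gamma/\varphi$, and let $s$ be the number of orbits in $P_\Gamma$. By the Riemann-Hurwitz formula, the anti-invariant part of $Q_\Gamma$ has dimension
$$e=h+h'-2+s.$$
By $(**)$ we have $e\leq 1$, and $e=0$ if a node is moved. If $C$ is irreducible, then $s\geq 8-h$ and $e\geq 6$. If $C$ is reducible and no node is moved, then $P_\Gamma$ contains three fixed points, so $h\geq 1$ and $e\geq 2$.

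Hence $C$ is reducible, two nodes are interchanged, $h=0$ and $s=2$. This means that $\Gamma$ is a smooth rational curve meeting the rest of $C$ in the two interchanged nodes and in one more node. The same applies to the other component through the interchanged nodes. The union of these two components contradicts Lemma \ref{threeconn}.
\end{proof}

\section{The divisor of plane septics in codimension two}

Let $\mathcal T:=\cM_{8,4}^1$ be the tetragonal locus, which is irreducible of codimension two in $\cM_8$. For the geometry of nets of degree $7$ used below, compare \cite{IM}.

\begin{proposition}\label{sing}
Outside a subset of codimension at least three in $\cM_8$, the divisor $\cM_{8,7}^2$ is smooth away from $\mathcal T$, and along $\mathcal T$ it has four smooth branches with distinct tangent hyperplanes. The divisor $\Theta_{\mathrm{null}}$ is smooth outside a subset of codimension at least three in $\cS_8^+$.
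\end{proposition}
\begin{proof}
We may ignore curves with automorphisms. Let $L\in W^2_7(C)$ have $h^0(L)=3$. Suppose that the kernel of the Petri map
$$H^0(L)\otimes H^0(K_C-L)\longrightarrow H^0(K_C)$$
is spanned by a single tensor $\sum x_i\otimes y_i$, and that the quadratic differential $\sum y_i\,dx_i$ is non-zero. By the deformation theory of linear series \cite[Chapter XXI]{ACG}, the deformations of $(C,L)$ then form a smooth hypersurface germ in $\cM_8$, with this differential as conormal vector. The nets $L$ and $K_C-L$ give the same germ.

To list the nets on $C$, assume that $L$ maps $C$ birationally onto a plane septic. Let $M\neq L$ be a line bundle of degree at most $7$ generated by three independent sections $y_0,y_1,y_2$. Suppose that there are two independent relations $\sum \ell_i(x)y_i=0$ with linear coefficients. This is automatic if $M\neq K_C-L$, because then $h^0(L+M)\leq 7$. The map $(y_0:y_1:y_2)$ is given by the $2\times 2$ minors of the matrix of coefficients. These minors are not all zero, since the $y_i$ are independent, and they have no common factor, since $M\neq L$. Hence:

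\vskip 3pt
\noindent $(\dagger)$ The net is cut out by the conics through a plane scheme of length $3$, which absorbs $14-\deg M\geq 7$ intersections with the septic.

\vskip 3pt
\noindent For a curvilinear scheme, the number absorbed is the sum of the multiplicities of the septic at three points, possibly infinitely near. For the square of a maximal ideal it is twice the multiplicity.

Suppose first that $[C]\notin \mathcal T$. Then $C$ has no $\mathfrak g^2_6$, and every $\mathfrak g^2_7$ gives a septic with only double points. So $(\dagger)$ cannot occur. It follows that $W^2_7(C)=\{L,K_C-L\}$, and that the Petri kernel is one-dimensional unless $2L=K_C$. The latter happens in codimension three, by \cite{Te}. If $\sum y_i\,dx_i$ vanished, then $y$ would be the Gauss map of the septic, which has degree at least $28-7$ rather than $7$. So $\cM_{8,7}^2$ is smooth at $[C]$.

Next, let $Y$ be the blow-up of $\PP^2$ at five general points, with line class $l$ and exceptional curves $e_0,\ldots,e_4$. Take a general curve
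$$C\in |7l-3e_0-2(e_1+\cdots+e_4)|$$
and set $L:=\OO_C(l)$. The conic pencil $F:=l-e_0$ cuts a $\mathfrak g^1_4$ on $C$, and $K_C=\OO_C(2F+F')$ for the conic pencil $F':=2l-e_1-\cdots-e_4$. The four singular members $\Gamma+\Gamma'$ of $|F'|$ give eight distinct nets $\OO_C(F+\Gamma)$ of degree $7$, forming four adjoint pairs. One of them is $L$.

Now $(\dagger)$ holds exactly for the six nets of conics through the triple point and two of the nodes. These are the nets $\OO_C(F+\Gamma)$ other than $L$ and $K_C-L$. Therefore $C$ has no $\mathfrak g^2_6$, the set $W^2_7(C)$ consists of the eight nets above, and the Petri kernel of $L$ is one-dimensional. The last statement holds for all eight nets, since each gives a plane model of the same kind. The pairs $(C,L)$ depend on $17+2=19$ parameters, so $[C]$ is a general point of $\mathcal T$.

Let $a_0,a_1$ be a basis of $H^0(F)$, and let $s,s'$ be equations of $\Gamma,\Gamma'$. The Petri kernel of $\OO_C(F+\Gamma)$ is spanned by $a_0s\otimes a_1s'-a_1s\otimes a_0s'$. The corresponding conormal vector is $(a_1da_0-a_0da_1)\,ss'$. The four sections $ss'$ define distinct members of $|F'|$, so these four vectors are non-zero and pairwise non-proportional. This proves the first assertion.

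Finally, $\Theta_{\mathrm{null}}$ is smooth wherever $h^0(\eta)=2$, its conormal vector being the Wronskian of the pencil $|\eta|$, see \cite{Nag}. If $h^0(\eta)\geq 4$, then $C$ has a $\mathfrak g^2_6$, and we have just seen that such curves lie in a proper closed subset of $\mathcal T$.
\end{proof}

\section{A Hodge index theorem and the coverings of $\X$}

Let $\lambda_i$ be the Chern classes of the Hodge bundle, and set $\gamma:=\kappa_4\lambda_7\lambda_8$, a class of codimension $19$ on $\Mb$. Let $Z$ be an irreducible projective variety with a generically finite surjective morphism to $\Mb$. We define a bilinear form on $N^1(Z)_{\mathbb R}$ by
$$\langle \xi,\xi'\rangle:=\int_Z \xi\cdot \xi'\cdot \gamma.$$

\begin{lemma}\label{hodge}
This form has at most one positive eigenvalue. Moreover, $\int_W\gamma\geq 0$ for every subvariety $W\subset Z$ of codimension two.
\end{lemma}
\begin{proof}
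After an alteration we may assume that $Z$ carries a family of stable curves. Let $Z'$ be a desingularization of its total space, so $\dim Z'=22$. The Hodge bundle and the relative dualizing sheaf $\omega$ are nef on $Z'$, see \cite{Ko}, and
$$\langle \xi,\xi'\rangle=\int_{Z'}\xi\cdot \xi'\cdot \omega^5\lambda_7\lambda_8.$$
By \cite[Theorem 7.4]{RT}, if $\Omega$ is a product of Schur classes of nef bundles, of total degree $n-2$ on a projective $n$-fold, then the form $\int\xi\xi'\Omega$ on $H^{1,1}$ is a limit of forms of signature $(+,-,\ldots,-)$. This gives the first statement. Such products of top degree are non-negative \cite[Remark 5.4]{RT}, and the same construction over $W$ gives the second.
\end{proof}

\begin{lemma}\label{central}
Let $S'\to \Sb$ be a birational morphism from a smooth projective variety. Let $f:Z\to S'$ be a finite Galois cover with group $G$, where $Z$ is normal and irreducible, which is \'etale outside a simple normal crossing divisor. If a component $D'$ of this divisor satisfies $\langle D',D'\rangle>0$, then its inertia group is central in $G$.
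\end{lemma}
\begin{proof}
Locally $f$ is a toric cover. So $Z$ is $\mathbb Q$-factorial, and the irreducible components $D_1,\ldots,D_k$ of $f^{-1}(D')$ are pairwise disjoint. They are permuted transitively by $G$, so $\langle D_j,D_j\rangle>0$ for all $j$. Lemma \ref{hodge} forces $k=1$. The inertia group is therefore normal. It embeds in $\mathbb C^*$ through its action on the normal line to $D_1$, and this character is invariant under conjugation. Hence it is central.
\end{proof}

We need two intersection numbers. The class $\lambda_7\lambda_8$ vanishes on the boundary of $\Mb$, and $u:=\int\kappa_6\lambda_7\lambda_8$ is positive \cite{Fa}. Faber's intersection number formula, see \cite{GP} and \cite{BS}, reads in genus $8$
$$\int_{\overline{\cM}_{8,n}}\psi_1^{k_1}\cdots\psi_n^{k_n}\lambda_7\lambda_8=\frac{(13+n)!\ 15!!}{15!\ \prod(2k_i-1)!!}\ u,\qquad k_i\geq 1,\quad \sum k_i=6+n.$$
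We apply it to $(5,3)$, $(6,2)$ and $(5,2,2)$. Writing each $\kappa$-monomial for its integral against $\lambda_7\lambda_8/u$, we get
$$\kappa_4\kappa_2+1=143,\qquad \kappa_5\kappa_1+1=65,\qquad \kappa_4\kappa_1^2+2\kappa_5\kappa_1+\kappa_4\kappa_2+2=\tfrac{11440}{3}.$$
Since $\kappa_1=12\lambda$ on $\cM_8$, it follows that
\begin{equation}\label{numbers}
\int_{\Mb}\kappa_2\gamma=142\,u,\qquad \int_{\Mb}\lambda^2\gamma=\frac{664}{27}\,u.
\end{equation}
We also need the class of the tetragonal locus in $A^2(\cM_8)_{\mathbb Q}$, which is the case $k=4$ of the formula for $\cM_{2k,k}^1$ in \cite{Ta}:
\begin{equation}\label{tetra}
[\mathcal T]=\frac{65}{288}\kappa_1^2-3\kappa_2=\frac{65}{2}\lambda^2-3\kappa_2.
\end{equation}

Let $\cS^0\subset \cS_8^+$ be the preimage of the locus of curves without automorphisms.

\begin{lemma}\label{simply}
The smooth locus of $\cV$ is simply connected. In particular $\Cl(\cV)$ is torsion free.
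\end{lemma}
\begin{proof}
The group $\pi_1(\cS^0)$ is the stabilizer of an even quadratic form $q$ on $H_1(C,\mathbb Z/2)$ in the mapping class group. It surjects onto $\pi_1(\cV_{\reg})$, and the kernel contains the loops around $A_0$ and $B_0$. These are the Dehn twists along non-separating curves $a$ with $q(a)=1$, and the squares of the twists along those with $q(a)=0$. The squares of all non-separating twists generate the level two subgroup \cite{Hu}. The quotient of $\pi_1(\cS^0)$ by this subgroup is $O^+(16,\mathbb F_2)$, which is generated by the transvections in vectors with $q(a)=1$, see \cite{Di}.
\end{proof}

\begin{proposition}\label{abelian}
Every finite quotient $G$ of $\pi_1(\X_{\reg})$ is abelian.
\end{proposition}
\begin{proof}
By Proposition \ref{mmp} we have $\pi_1(\X_{\reg})=\pi_1(\cU_{\reg})$. So $G$ is the group of a connected Galois cover of $\cS^0-(\B\cup\thet)$ which is unramified along $A_0$ and $B_0$.

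We choose a resolution $\sigma:S'\to \Sb$ on which the complement of $\cS^0-(\B\cup\thet)$ becomes a simple normal crossing divisor. Over the generic point of each codimension two subvariety $W\subset \cS_8^+$, we can prescribe $\sigma$ to be a given embedded resolution of the plane curve singularity transversal to $W$. If $\B'$ is the strict transform of $\B$, then on $\cS_8^+$
$$\sigma_*(\B'^2)=\B^2-\sum_W c_W[W],$$
where $c_W$ is the sum of the squares of the multiplicities of $\B$ at the points blown up in the transversal slice.

We proceed as follows. First blow up $\pi^{-1}(\mathcal T)$. By Proposition \ref{sing} this contributes $16$ to $c_W$, and it makes $\B$ smooth and transversal to the exceptional divisor. Next blow up the points at which the strict transforms of $\B$ and $\thet$ meet, until they are disjoint. Each such blow-up contributes $1$ and lowers their local intersection number by at least $1$. No further blow-up on $\B$ is needed. We obtain an inequality of cycles
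$$\sum_W c_W[W]\leq 16\,\pi^*[\mathcal T]+\B\cdot \thet.$$
On $\cS_8^+$ we have $\B\equiv 22\lambda$ and $\thet\equiv \frac14\lambda$. Using Lemma \ref{hodge}, (\ref{numbers}) and (\ref{tetra}), we find
\begin{align*}
\frac1d\langle \B',\B'\rangle&\geq \int_{\Mb}\Bigl(484\lambda^2-16\bigl(\tfrac{65}2\lambda^2-3\kappa_2\bigr)-\tfrac{11}2\lambda^2\Bigr)\gamma\\
&=\Bigl(48\cdot 142-\frac{83}{2}\cdot\frac{664}{27}\Bigr)u>0.
\end{align*}
By Lemma \ref{central}, the inertia group $I$ of $\B$ is central in $G$.

The intermediate cover with group $G/I$ is unramified along $\B$, hence by purity it is \'etale over $\cS^0-\thet$. For this cover, Proposition \ref{sing} allows us to use a resolution which is an isomorphism over all codimension two points of $\cS_8^+$. The strict transform $\Theta'$ of $\thet$ then satisfies $\langle\Theta',\Theta'\rangle=\frac d{16}\int\lambda^2\gamma>0$. So its inertia group $J$ is a central cyclic subgroup of $G/I$.

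The cover with group $(G/I)/J$ is \'etale over $\cV_{\reg}$, and is therefore trivial by Lemma \ref{simply}. Thus $G/I$ is cyclic. Since $I$ is central, $G$ is abelian.
\end{proof}

\section{The canonical double cover}

\begin{proposition}\label{torsion}
The torsion subgroup of $\Cl(\X)$ has order two and is generated by $K_{\X}$.
\end{proposition}
\begin{proof}
We have $\Cl(\X)=\Cl(\cV)/\langle \thet,\B\rangle$. By (\ref{can}) and Lemma \ref{simply},
\begin{equation}\label{twoK}
2K_{\cV}=\B+16\thet \quad\mbox{in } \Cl(\cV).
\end{equation}
A torsion class on $\X$ is represented by some $L\in \Cl(\cV)$ with $L\equiv x\thet+y\B$, where $x,y\in \mathbb Q$. We show that $x\in \mathbb Z$ and $2y\in \mathbb Z$.

For $k=5$ and $k=9$ we construct a test curve. On $\PP^1\times \PP^1\to \PP^1$, let $h$ be the class of a constant section and $f$ the class of a fibre. Take the double cover branched along $k$ constant sections and a general curve in $|(18-k)h+2f|$, and resolve its $2k$ nodes by curves $E_j$. The relative dualizing sheaf is $\omega=7h+f$. Let $\Sigma$ be the reduced strict preimage of the $k$ sections, so that $2\Sigma+\sum E_j=kh$. Then $\eta:=\Sigma+\frac{7-k}2h$ satisfies
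$$2\eta=\omega-f-\textstyle\sum E_j,\qquad \eta\cdot E_j=1.$$
On smooth fibres $h^0(\eta)=(9-k)/2$, which is even. All singular stable fibres are irreducible. We thus get a map from $\PP^1$ to the smooth stack of even spin curves rigidified by $\pm1$, with image in $\cV$. A Weil divisor on $\cV$ defines a line bundle on that stack, so it has integral degree on this curve.

Here $\lambda$ has degree $8$ and $\beta_0$ has degree $2k$. The degree of $\alpha_0$ is the number $4(17-k)$ of vertical tangents of the branch curve. Hence
$$\deg \thet=\frac{k-9}4,\qquad \deg \B=22\cdot 8-3\cdot 68=-28.$$
The two values of $k$ show that $\thet$ and $\B$ are independent, that $x\in \mathbb Z$, and that $28y\in \mathbb Z$.

Next, $\pi_*(L-x\thet)=dy\,(22\lambda-3\delta_0)$ is an integral class on $\pi(\cV)$, where we have used Lemma \ref{cone}. So $dy\in \mathbb Z$. As $\gcd(28,d)=4$, we get $4y\in \mathbb Z$.

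If $2y\notin \mathbb Z$, then (\ref{twoK}) shows that $K_{\cV}$ is divisible by two in $\Cl(\cV)$. Consider general curves of genera $2$ and $4$, with even theta-characteristics, joined by three exceptional components. At this point $\cV$ is locally $(\mathbb C^3/\pm1)\times \mathbb C^{18}$. The local class group is $\mathbb Z/2$ and is generated by the canonical class. So $K_{\cV}$ is not divisible by two.

Therefore $2y\in \mathbb Z$. By (\ref{twoK}), the value $y=\frac12$ is attained by the canonical class.
\end{proof}

\begin{proof}[Proof of Theorem \ref{minimal}]
In view of Propositions \ref{mmp}, \ref{terminal} and \ref{torsion}, only uniqueness remains. A birational map between minimal models is an isomorphism in codimension one. As $\rho(\X)=1$, such a map preserves ampleness, so it is an isomorphism.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The characters of finite order of $\pi_1(\X_{\reg})$ correspond to the torsion classes in $\Cl(\X)$. Propositions \ref{abelian} and \ref{torsion} thus show that the \'etale fundamental group of $\X_{\reg}$ is $\mathbb Z/2$. The only connected quasi-\'etale covers of $\X$ are therefore $\X$ and $\Xt$.

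By the singular Beauville-Bogomolov theorem \cite[Theorem 1.5]{HP}, some quasi-\'etale cover of $\X$ is a product of an abelian variety, irreducible Calabi-Yau varieties and irreducible symplectic varieties. This cover has trivial canonical class, so it is $\Xt$. There is no abelian factor, because $\Xt$ has no further covers. Write $\Xt=X_1\times\cdots\times X_r$.

The tangent sheaf of each $X_i$ is stable by \cite{GGK}, and no $X_i$ carries a reflexive $1$-form. Hence $\mathrm{End}(T_{\Xt})=\mathbb C^r$. The covering involution permutes the primitive idempotents of this algebra, so it permutes the fibrations $\Xt\to X_i$. If it had more than one orbit, then a sum of pull-backs of ample classes from the factors in one orbit would descend to a non-zero nef class on $\X$ which is not ample. This contradicts $\rho(\X)=1$.

So either $r=1$, or $r=2$ and the two factors have the same dimension. Since $21$ is odd, $r=1$ and $\Xt$ is not symplectic. Thus $\Xt$ is an irreducible Calabi-Yau variety.

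On the stack of smooth spin curves the canonical bundle is $\lambda^{\otimes 13}$. The section $\chi_{22}$ exists by Lemma \ref{cone}. The section $\vartheta^8$ of $\lambda^{\otimes 4}$ vanishes exactly on $\Theta_{\mathrm{null}}\equiv\frac14\lambda$, hence to order $16$. By (\ref{twoK}), the product $\chi_{22}\vartheta^8$ has the same divisor as the bicanonical form of $\X$. Regular functions on $\cS_8^+$ are constant, so the two forms are proportional. This gives the stated equation.
\end{proof}

\begin{proof}[Proof of Corollary \ref{invariants}]
Since $\X$ is terminal, $P_n=h^0(\X,nK_{\X})$, and the plurigenera are read off from Theorem \ref{minimal}. A holomorphic $p$-form on a smooth model pulls back to a reflexive form on $\Xt$, so it vanishes for $0<p<21$. The case $p=21$ is $P_1=0$. Finally, the proof of Theorem \ref{minimal} shows that every birational automorphism is an automorphism of $\X$ preserving a polarization. These form a linear algebraic group, which is finite because $\X$ is not uniruled.
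\end{proof}

\section{A non-abelian theta divisor and the image of $\thet$}

Let $E$ be the dual of the tautological subbundle on $\GG$. By Bott's theorem, $\ad E(-i)$ has no cohomology for $0\leq i\leq 6$. The Koszul complex then gives $H^*(S,\ad E)=0$ for every smooth surface linear section $S$ of $\GG$. On such a surface $c_1(E)^2=14$ and $c_2(E)=5$.

\begin{lemma}\label{vanishing}
For a general $[C,\eta]\in \thet$ one has $H^0(C,\ad E\otimes \eta)=0$.
\end{lemma}
\begin{proof}
It suffices to find one example. Start with the surface $S$ from (2) in Section 1. As $H^2(S,\ad E)=0$, the bundle $E$ deforms with the polarized surface, and so small deformations of $S$ remain linear sections of $\GG$. We may thus assume that $\mathrm{Pic}(S)$ has rank two. Then $\mathrm{Pic}(S)=\mathbb ZF_1\oplus \mathbb ZF_2$, since $F_1\cdot F_2=7$ and a proper even overlattice would contain $F_1/7$ or $F_2/7$.

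We claim that $E$ is stable on a general member of $|F_2|$. Otherwise, its degree being $7$, the relative Harder-Narasimhan filtration gives an exact sequence
$$0\longrightarrow \OO_S(M)\longrightarrow E\longrightarrow \mathcal I_\xi(C-M)\longrightarrow 0,$$
where $\xi$ is finite and $M=aF_1+bF_2$ with $a\geq 1$. Now
$$5=c_2(E)\geq M\cdot (C-M)=\tfrac72\bigl(1-(2a-1)(2b-1)\bigr),$$
which forces $b\geq 1$. Then $2M-C$ is effective, and $E$ has a non-zero nilpotent endomorphism. This contradicts $H^0(S,\ad E)=0$.

It follows that $\ad E$ has no cohomology on a general member of $|F_2|$. So $\ad E(-F_2)$ has no cohomology on $S$. By symmetry and Serre duality, neither does $\ad E(F_1)$. We conclude by tensoring the following sequence with $\ad E$:
\[0\longrightarrow \OO_S(-F_2)\longrightarrow \OO_S(F_1)\longrightarrow \eta\longrightarrow 0.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{point}]
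Let $q$ be the universal curve over the stack of even spin curves lying above $\Gr^\circ$. The complex $Rq_*(\ad E\otimes \eta)$ has rank zero and is generically exact by Lemma \ref{vanishing}. Its determinant cuts out an effective divisor supported where $H^0(\ad E\otimes\eta)\neq 0$. By Grothendieck-Riemann-Roch, $-c_1(Rq_*\eta)=\frac12\lambda-\frac18\alpha_0=2\thet$, and this divisor has class
$$-3c_1(Rq_*\eta)+q_*\bigl(4c_2(E)-c_1(E)^2\bigr)=6\thet+6H=6\thet+\tfrac23\lambda.$$
By (1), the divisor descends to $\cV-\B$. So does the linear equivalence, since $PGL(V)$ has no non-constant units. Let $\fP\subset \Sb$ be the closure of the descended divisor. Then $\phi_*\fP\equiv \frac23\lambda$ is ample on $\X$, and $R\cdot \fP=-6+6=0$.

By Lemma \ref{vanishing}, $\fP$ does not contain $\thet$. A general curve $R$ is therefore contained in the open set
$$\cW:=\cV-(\B\cup \fP).$$
As $R$ meets $A_0$ and $B_0$, the divisor $\fP$ has no boundary component. Hence the support of $\phi_*\fP$ is the locus in the statement.

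Let $f\neq 0$ be a regular function on the affine variety $\X-\phi_*\fP$. On $\cW$ we can write $\mathrm{div}(f)=F+n\thet$, where $F$ is effective and does not contain $\thet$. Intersecting with $R$ gives $n=R\cdot F\geq 0$. So $f$ is regular on $\cW$, and $\phi$ restricts to a morphism $\cW\to \X-\phi_*\fP$. It remains to show that $f$ is constant on $\thet\cap \cW$.

The smooth quadrics containing $\GG$ form one $PGL(V)$-orbit. Fix one of them, and consider the smooth projective variety
$$\cF:=\{(N,U): N\subset U\subset N^{\perp}\subset \wedge^2V,\ \dim N=5,\ \dim U=8\}.$$
It is a $G(3,5)$-bundle over the orthogonal Grassmannian $OG(5,15)$, so it has Picard number two. By (2) there is a dominant rational map $r:\cF\dashrightarrow \thet$. Since $\pi$ is finite and $\cF$ is normal, $r$ is regular wherever $C_U$ is a stable curve. Let $\cF^\circ$ be the open set of such points which map to $\cW$.

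The set $\cF^\circ$ contains a line in a fibre $G(3,5)$, namely a line mapping onto $R$. This line has a point $(N,U)$ at which the quadric has rank $2$ on $U$, hence a $6$-dimensional kernel. Varying $N$ inside that kernel gives a $\PP^5\subset \cF$ on which $\pi\circ r$, and therefore $r$, is constant. So this $\PP^5$ also lies in $\cF^\circ$.

The first line is contracted by the projection to $OG(5,15)$, whereas a line in the $\PP^5$ is not. The two lines therefore span $N_1(\cF)_{\mathbb Q}$. The polar divisor of $r^*f$ misses both, so it is numerically trivial, and hence zero. Thus $r^*f$ is constant, and $\thet$ is contracted to a point of $\X-\phi_*\fP$.

By (\ref{can}), the discrepancy of $\thet$ over $\X$ equals $8$. A divisor centred at a smooth point of a $21$-fold has discrepancy at least $20$, so this point is singular. The last assertion follows from the uniqueness in Theorem \ref{minimal}.
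\end{proof}

\end{document}
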